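\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ub}{\underline u}
\newcommand{\Ho}{\mathcal H_{u_\infty}}
\newcommand{\Hb}{\underline{\mathcal H}}
\newcommand{\Lb}{\underline L}
\newcommand{\Xb}{\underline X}
\newcommand{\etb}{\underline\eta}
\newcommand{\chib}{\underline\chi}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\no}{\mathring\nabla}
\title{Sharp Formation of Trapped Surfaces for the Einstein--Euler System with Large Anisotropic Data}
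\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that short pulses of a perfect fluid and gravitational radiation form trapped surfaces, with no symmetry and no smallness assumption on the fluid. Every smooth pulse of nonzero energy does so if it is injected fast enough. This includes a jet of polytropic gas confined to an arbitrarily small solid angle and surrounded by vacuum. We compute the outgoing expansion to leading order. This gives one sharp criterion for the sum of the shear and fluid fluxes, and it identifies the limiting boundary of the trapped region as the solution of an elliptic equation on the sphere. For the radiation fluid the estimates are uniform up to past null infinity, which yields a scale-critical result. These theorems improve on a recent theorem of An and Yu, in which the fluid is almost spherically symmetric and one of the two fluxes must be large in every direction.
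\end{abstract}

\section{Introduction}

The subject of this paper is the Einstein--Euler system in $3+1$ dimensions,
\begin{equation}\label{EE}
G(g)=\kappa T,\qquad T=(\rho+p)V^\flat\otimes V^\flat+pg,\qquad \dv T=0,\qquad \dv(nV)=0.
\end{equation}
The fluid has future unit velocity $V$, energy density $\rho$, pressure $p$, particle density $n$ and entropy per particle $s$. We put $H=(\rho+p)/n$ and $c^2=(\partial p/\partial\rho)_s$. The constant $\kappa>0$ only fixes the unit of length, since $(\kappa g,\kappa^{-1/2}V)$ solves \eqref{EE} with $\kappa=1$. We allow two types of equation of state.
\begin{itemize}
\item[(A)] The function $\rho(n,s)>0$ is smooth for $n>0$, the pressure $p=n\partial_n\rho-\rho$ satisfies $0\le p\le\rho$, and $0<c^2\le c_0^2<1$. The fluid stays away from vacuum.
\item[(B)] $p=e^sn^{1+2/N}$ and $\rho=n+Np/2$ for an integer $N\ge3$. Vacuum is allowed.
\end{itemize}
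Type (B) includes the adiabatic exponents $5/3$, $7/5$ and $4/3$. The \emph{radiation fluid} $\rho=3p=e^sn^{4/3}$ is of type (A).

We ask which short pulses of fluid and radiation create a closed trapped surface, that is, a compact spacelike two-surface with both future null expansions negative. We also ask where such surfaces lie.

\subsection{Background}

Christodoulou \cite{Chr} introduced the short pulse method and used it to form trapped surfaces in vacuum, from data on a finite cone or at past null infinity. Klainerman and Rodnianski \cite{KR} enlarged the class of data. Klainerman, Luk and Rodnianski \cite{KLR} removed the requirement that energy arrive from every direction, and An and Luk \cite{AL} proved a scale-critical version; see also \cite{An}. For fluids in spherical symmetry we refer to \cite{OS,BL}.

The first fluid-driven result outside spherical symmetry is due to An and Yu \cite{AY}. They inject a fluid with Lorentz factor of order $\delta^{-1/2}$ through a piece of an outgoing cone of length $\delta$ and radius $|u_\infty|$. With $\kappa=1$, they obtain a trapped sphere of radius about $|u_T|$ if one of the inequalities
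\begin{equation}\label{AYcond}
|u_\infty|^2\int_0^\delta|\hat\chi|^2\,d\ub>5|u_T|,\qquad\qquad |u_\infty|^2\int_0^\delta T_{44}\,d\ub>8|u_T|
\end{equation}
holds along every generator. The logarithmic enthalpy, the entropy, the angular velocity and the weighted derivatives of all fluid variables are assumed to be $O(\delta^{1/5})$. The fluid is therefore almost spherically symmetric. Vacuum is excluded, and $|u_\infty|$ is bounded.

Shiromizu, Izumi and Yoshida \cite{SIY} have since derived a criterion for the sum of the two fluxes, again in every direction, for unspecified matter. They assume both the existence of the solution and a hierarchy of estimates for it.

\subsection{Geometric Setting and Main Results}\label{SS:main}

Let $u_\infty<u_T<0$ and $\mathcal D=[u_\infty,u_T]\times[0,\delta]\times\Sp$, with coordinates $(u,\ub,\theta)$. We write
\begin{equation}\label{metric}
g=-4\Omega^2du\,d\ub+\gamma_{AB}(d\theta^A-b^Adu)(d\theta^B-b^Bdu),\qquad \gamma=R^2\mathring\gamma\,e^{\Psi},
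\end{equation}
where $\mathring\gamma$ is the unit round metric and $\Psi$ is symmetric and trace-free. The level sets $\mathcal H_u$ and $\Hb_{\ub}$ meet in spheres $S_{u,\ub}$. Put $L=\partial_{\ub}$ and $\Lb=\partial_u+b$, and let $\chi,\chib$ be the second fundamental forms of the spheres along $e_4=\Omega^{-1}L$ and $e_3=\Omega^{-1}\Lb$. We use the variables
\[
r=|u|,\qquad v=\ub/\delta .
\]
The fluid is described by $U=(P,s,q,w)$, where $q>0$ and the one-form $w$ on $\Sp$ are defined by
\begin{equation}\label{qw}
g(V,L)=-\delta^{-1/2}rq,\qquad g(V,\partial_{\theta^A})=rw_A .
\end{equation}
We take $P=p$ for type (A) and $P=p^{1/(N+2)}$ for type (B). For the radiation fluid we take $P=r^4p$.

For fixed $\theta$, consider the flat metric $-4\,du\,dv+r^2|dy|^2$, where $y\in T_\theta\Sp$. The \emph{reduced Euler system} consists of the Euler equations on this metric, in the form \eqref{Euler} below, for flows that are independent of $y$ and have velocity
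\begin{equation}\label{V0}
\frac{rq}2\,\partial_u+\frac{1+|w|^2}{2rq}\,\partial_v+\frac wr\cdot\partial_y .
\end{equation}
It is a system in the two variables $(u,v)$, with $\theta$ as a parameter. It contains neither $\delta$ nor $\kappa$.

A \emph{profile} consists of a smooth symmetric trace-free tensor $\psi(v,\theta)$ with $\psi(0,\cdot)=0$ and a smooth solution $U_0(u,v,\theta)$ of the reduced Euler system. Fix $0<\nu\le\frac12$. Characteristic data on $\Ho\cup\Hb_0$, normalized as in Section \ref{S:data}, \emph{follow the profile} if
\begin{equation}\label{follow}
\Psi=\delta^{1/2}r^{-1}\psi+O(\delta^{1/2+\nu}),\qquad U=U_0+O(\delta^\nu),
\end{equation}
together with all tangential derivatives in $(u,v,\theta)$. Profiles and data are taken to be defined slightly beyond $u=u_T$ and $v=1$, with $P\ge0$ for type (B). From the profile we compute
\begin{align}
F_v(\theta)&=\int_0^v\Big(\tfrac14|\partial_v\psi|^2+\kappa r^4(\rho+p)q^2\Big)(u_\infty,v',\theta)\,dv',\label{F}\\
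\Lambda_v(u,\theta)&=\kappa\int_{u_\infty}^u\Big(r^2\big(\rho-p+(\rho+p)|w|^2\big)\Big)(u',v,\theta)\,du'\ \ge0,\label{Lambda}
\end{align}
and we set $F=F_1$ and $\Lambda=\Lambda_1$. Thus $F$ is the limit of $|u_\infty|^2\int_0^\delta(|\hat\chi|^2+\kappa T_{44})\,d\ub$, the total injected flux. The term $\Lambda$ is the flux of the fluid that falls behind the pulse and leaves through $\Hb_\delta$.

If $F\not\equiv0$, the equation
\begin{equation}\label{horizon}
2r_F\,(1-\mathring\Delta\log r_F)=F
\end{equation}
has a unique smooth positive solution $r_F$ on $\Sp$. If $\bar F$ denotes the mean of $F$, then
\begin{equation}\label{rFbounds}
\frac{\bar F^2}{2e\max F}\le r_F\le\frac{\max F}2 ;
\end{equation}
see Lemma \ref{L:horizon}. For constant $F$ we have $r_F=F/2$.

\begin{theorem}[Sharp formation criterion]\label{T1}
For any profile, any data that follow it, and all sufficiently small $\delta$, the system \eqref{EE} has a smooth solution on $\mathcal D$ with these data. It has the following properties.
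\begin{enumerate}
\item[(i)] We have $\tr\chib<0$ on $\mathcal D$, and $r^2\tr\chi=2r-F+\Lambda+O(\delta^\nu)$ on $\Hb_\delta$. Hence $S_{u_T,\delta}$ is trapped if
\begin{equation}\label{criterion}
F>2|u_T|+\Lambda(u_T,\cdot)\quad\text{on }\Sp,
\end{equation}
and it is not trapped if the opposite strict inequality holds at some point.
\item[(ii)] Suppose that $0\not\equiv F<2|u_\infty|$, and fix $\beta>0$ before choosing $\delta$. No closed trapped surface meets $\Ho$ or lies in $\Hb_0$. Every closed trapped surface in $\mathcal D$ lies in $\{r<(1+\beta)r_F(\theta)\}$.
\item[(iii)] Suppose in addition that $|u_T|<\min r_F$ and $\Lambda\le\Lambda_*$, where $\Lambda_*>0$ depends only on $F,\beta,u_T$. Then $\Hb_\delta$ contains a trapped sphere that lies in $\{r>(1-\beta)r_F(\theta)\}$.
\end{enumerate}
\end{theorem}

Every smooth choice of $U$ on the initial sphere, with arbitrary dependence on $\theta$, generates a fluid profile independent of $v$. Fluid data that vary slowly in $v$ also generate profiles (Lemma \ref{L:flow}). If the injection is fast enough, no condition on the shape of the pulse remains.

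\begin{theorem}[Arbitrary pulses]\label{T2}
Let $\psi$ and $(P,s,q,w)$ be arbitrary smooth functions of $(v,\theta)\in\mathbb R\times\Sp$, independent of $v$ for large $|v|$, with $\psi(0,\cdot)=0$. For type (B), let $P\ge0$ be supported in $\{0<v<1\}$. Compute $F$ with $\kappa=1$, and assume only that
\[
0\not\equiv F<2|u_\infty| .
\]
On $\Ho$ prescribe $\Psi=\delta^{1/2}r^{-1}\psi$ and $U=(P,s,\lambda q,w)$, and take $\kappa=\lambda^{-2}$, so that $F$ does not depend on $\lambda$. Fix $\beta>0$ and $u_T$ with $|u_T|<\min r_F$.

If $\lambda\ge\lambda_0$ and $\delta\le\delta_0(\lambda)$, then there are data on $\Hb_0$ with $\hat\chib=0$ for which the solution exists on $\mathcal D$ and the conclusions of (ii) and (iii) hold. If $\min F>2|u_T|$, then $S_{u_T,\delta}$ is trapped. For type (B), $\Hb_0$ is a vacuum Minkowski cone.
\end{theorem}

When $p=c^2\rho$, taking $\kappa=\lambda^{-2}$ amounts to keeping $\kappa=1$ and diluting the fluid by the factor $\lambda^2$. In general it means that the cone is small compared with the length $\rho^{-1/2}$. The ratio $F/|u_\infty|$, which measures the initial concentration, may be as small as we wish. For type (B) we may take $\psi=0$ and let the gas occupy an arbitrarily small cap of $\Sp$.

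\begin{theorem}[Injection from past null infinity]\label{T3}
For the radiation fluid, $\lambda_0$ and $\delta_0(\lambda)$ in Theorem \ref{T2} can be chosen independently of $u_\infty$ as $u_\infty\to-\infty$. There is also a solution on $\{-\infty<u\le u_T,\ 0\le\ub\le\delta\}$ for which the same conclusions about trapped surfaces hold and
\[
r\Psi\to\delta^{1/2}\psi,\qquad U\to(P,s,\lambda q,w)\qquad\text{as }u\to-\infty .
\]
\end{theorem}

This result is scale-critical in the sense of \cite{AL,An}. Take $\delta=1/a$ and $|u_\infty|=1/(\delta'a)$, and multiply all lengths by $\delta'a$. We obtain a pulse of width $\delta'$ on a cone of radius one, with $|\hat\chi|^2+\kappa T_{44}=O(a)$, which forms a trapped surface of size $\delta'a$. Here $a$ is a fixed large number and $\delta'$ is arbitrarily small.

\begin{remark}[Comparison with \cite{AY}]
The two fluxes now add, the fluid may be large and anisotropic, and no lower bound in every direction is needed. When $\Lambda$ is negligible, the constants $5$ and $8$ in \eqref{AYcond} become the optimal constant $2$. If $U_0$ is independent of $v$, the right side of \eqref{criterion} equals $|u_T|^2\tr\chi(u_T,0)+O(\delta^\nu)$. The hypothesis of \cite{AY} on $\Hb_0$ bounds this by $3|u_T|+o(1)$.

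Since $V(\log H)=-c^2\dv V$, a converging flow has almost constant enthalpy, as in \cite{AY}, only if the sound speed is small. We do not require this, but Remark \ref{R:cold} shows that our estimates persist for such cold fluids.
\end{remark}

\begin{remark}[Limitations]
We assume bounds on all derivatives of the data, uniformly in $\delta$. In \cite{AY} only finitely many derivatives are bounded, and the gravitational norms may grow slowly as $\delta\to0$. Smoothness of $U_0$ is a real hypothesis in Theorem \ref{T1}, because the reduced system can form shocks, and we do not treat these. For type (B) the density tends to zero smoothly, so the boundary of the gas is not a physical vacuum boundary.
\end{remark}

\subsection{Physical Heuristics}

Divide the Minkowski metric by $\delta$ and use $y=\delta^{-1/2}\theta$ as a local angular coordinate. As $\delta\to0$ we obtain $-4\,du\,dv+r^2|dy|^2$. Different angles decouple in this limit, and the fluid moves as a test fluid. Since $\partial_v$ is a Killing field of the limit metric, we have the conservation law
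\begin{equation}\label{cons}
\partial_u\big(r^4(\rho+p)q^2\big)+\partial_v\big(r^2(\rho-p+(\rho+p)|w|^2)\big)=0 .
\end{equation}
Its density is exactly the matter term in the Raychaudhuri equation, and it holds at each angle separately. It replaces the sphere-integrated conservation of particle number in \cite{AY}. This is why we need no control of angular oscillation and lose no constant.

\subsection{New Ingredients}

We construct a solution in double null gauge up to an error that is smaller than every power of $\delta$ and $1/r$. Each step requires only integrations along null directions and a linear fluid equation in $(u,v)$. We then remove the error in a wave gauge, where the fluid causes no loss of derivatives. Near past null infinity the metric and the fluid are naturally measured in two different frames. Passing between them costs one power of $r$, and the factor $r^{-2}$ in the matter coupling compensates for it.

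\subsection{Other Related Results}

Several of our tools come from earlier work. The angular scale $\delta^{1/2}$ appears in \cite{KR}. Carruth \cite{Car} used the rescaling above, and its flat limit, to derive vacuum results from local existence theory. Formal series followed by a correction were used for vacuum short pulses by Reiterer and Trubowitz \cite{RT} and by Jaffe \cite{Jaf}. The reduction of a characteristic problem to a Cauchy problem is due to Rendall \cite{Ren90}. The variable $P$ for type (B) goes back to Makino \cite{Mak} and Rendall \cite{Ren92}. Our frame for the metric is a version of the one used near null infinity by Hintz and Vasy \cite{HV}.

The idea of moving the final sphere along $\Hb_\delta$ is from \cite{KLR}. See \cite{Le} for its geometric interpretation and \cite{AH} for the resulting vacuum horizons. Equation \eqref{horizon} is known from collapsing null shells \cite{Tod}. Li, Li and Zhu \cite{LLZ} form trapped surfaces for the Einstein--Euler system near a naked singularity, with the focusing supplied by the shear.

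\subsection{Organization of the Paper}

Section \ref{S:settings} records the equations, and Section \ref{S:data} states the existence theorem. That theorem is proved in Sections \ref{S:prelim}--\ref{S:energy}. Section \ref{S:trapped} deduces Theorems \ref{T1}--\ref{T3}.

\subsection{Notations}

We set
\[
\e=\delta^{1/2},\qquad x=1/r,\qquad t=\log x,\qquad z=\e x^{1/2},\qquad \mu=\delta^\nu x^{1/2}.
\]
Thus $\partial_t=x\partial_x=r\partial_u$. Since $x$ is bounded, $\e x\lesssim z\le\mu$. We treat two cases together. In the \emph{finite case}, $u_\infty$ is fixed and powers of $x$ play no role. In the \emph{uniform case}, the fluid is the radiation fluid and no constant may depend on $u_\infty$.

Let $\no$ be the round connection. The notation $f=O(\omega)$ means that $|\partial_t^i\partial_v^j\no^kf|_{\mathring\gamma}\le C_{ijk}\,\omega$ for all $i,j,k$. We write $O(\mu^\infty)$ if this holds for every power of $\mu$. That class is unchanged by multiplication with any power of $\delta$ or $x$. Constants depend on the profile through a compact set of states that contains its values, and through bounds for its derivatives in $(x,v,\theta)$. A function is \emph{boundary-flat} if it vanishes to infinite order on $\Ho\cup\Hb_0$.

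We use the classical local theory of quasilinear symmetric hyperbolic systems \cite{Kato}, which includes wave equations coupled to them through lower order terms. Smooth data have a unique local smooth solution, with finite propagation speed and smooth dependence on parameters. In $d$ space dimensions the solution continues as long as it stays in a compact set of states and one $H^j$ norm with $j>d/2+1$ stays bounded.

\section{Settings}\label{S:settings}

\subsection{The Euler Equations}

Let $\mathbf D$ be the connection of $g$ and $\Pi$ the projection orthogonal to $V$. We use the Euler equations in the form
\begin{equation}\label{Euler}
a\,V(P)+f\dv V=0,\qquad \mathbf D_VV+f\,\Pi\,\mathbf DP=0,\qquad V(s)=0 .
\end{equation}
For type (A), with $P=p$, we have $f=1/(\rho+p)$ and $a=f^2/c^2$. For type (B),
\[
n=e^{-\frac{Ns}{N+2}}P^N,\qquad p=P^{N+2},\qquad a=\frac{N(N+2)}{e^{-\frac{Ns}{N+2}}+\frac{N+2}2P^2},\qquad f=\frac{aP}N ,
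\]
and these functions are smooth for all real $P$. In both cases $a>0$ and $f^2/a=c^2<1$. Moreover,
\[
\partial_Pp=(\rho+p)f,\qquad f\,\partial_P\rho=(\rho+p)a,\qquad f\,\partial_Pn=na .
\]
Hence $\dv T$ and $\dv(nV)$ are linear combinations, with smooth coefficients, of the left sides of \eqref{Euler}.

The variables $(q,w)$ parametrize the future unit vectors. On compact sets of states this remains true for metrics near \eqref{metric}. The derivative of $V$ with respect to $(q,w)$ is an isomorphism onto $V^\perp$. Pairing the second equation with this derivative turns \eqref{Euler} into an equivalent symmetric system for $U$. Its symbol at a covector $\xi$ is the quadratic form
\begin{equation}\label{symbol}
\xi(V)\big(a\dot P^2+g(\dot V,\dot V)+\dot s^2\big)+2f\dot P\,\xi(\dot V),\qquad \dot V\perp V .
\end{equation}
If $\xi$ is causal and $\xi(V)>0$, then $|\xi(\dot V)|\le\xi(V)|\dot V|$. Since $f^2<a$, the form \eqref{symbol} is then positive definite.

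We need one more property of the system.
\begin{equation}\label{onlyR}
\parbox{0.82\textwidth}{For a metric \eqref{metric}, the system solved for $\partial_uU$ contains no $u$-derivative of the metric other than $\partial_uR$.}
\end{equation}
Indeed, the second equation is equivalent to its covariant components along $\mathcal H_u$. These involve $V^\alpha\partial_\alpha V_i-\frac12(\partial_ig_{\alpha\beta})V^\alpha V^\beta$ with $i\ne u$. In $\dv V$, the derivative $\partial_u$ falls only on $|g|^{1/2}V^u=-R^2g(V,L)\,|\mathring\gamma|^{1/2}$.

\subsection{Geometric Quantities and Equations}

Let $\nabla$ and $K$ be the connection and the Gauss curvature of $\gamma$. Put
\begin{gather*}
\ell=\log\Omega,\qquad X=\tfrac12\mathcal L_L\gamma=\Omega\chi,\qquad \Xb=\tfrac12\mathcal L_{\Lb}\gamma=\Omega\chib,\\
\zeta^\sharp=-\tfrac14\Omega^{-2}\partial_{\ub}b,\qquad \eta=\zeta+\nabla\ell,\qquad \etb=-\zeta+\nabla\ell .
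\end{gather*}
The null structure equations (see \cite[Chapter 1]{Chr}, with the Ricci terms retained) give, for every metric \eqref{metric},
\begin{subequations}\label{S}
\begin{align}
\Ric(L,L)&=-2\Omega^2R^{-1}L(\Omega^{-2}LR)-|\hat X|^2,\label{S1}\\
\Ric(L,\cdot)&=\mathcal L_L\etb+\tr X\,\etb+\dv X-\nabla\tr X-2\nabla L\ell,\label{S2}\\
\Omega^2\Ric_{AB}&=(\mathcal L_{\Lb}X)_{AB}+\tfrac12\big(\tr\Xb\,X_{AB}+\tr X\,\Xb_{AB}\big)-2X_{C(A}\Xb_{B)}{}^C\notag\\
&\quad+\Omega^2\big(K\gamma_{AB}-2\nabla_{(A}\eta_{B)}-2\eta_A\eta_B\big),\label{S3}\\
\Ric(L,\Lb)&=-2\Lb L\ell-\Lb\tr X-X\cdot\Xb+2\Omega^2\big(\dv\eta+|\eta|^2+2\eta\cdot\etb-|\etb|^2\big).\label{S4}
\end{align}
\end{subequations}
The first two identities also hold with $(L,X,\etb)$ replaced by $(\Lb,\Xb,\eta)$. We note that $G(L,\Lb)=\Omega^2\gamma^{AB}\Ric_{AB}$ and $\Omega^2\gamma^{AB}G_{AB}=\Ric(L,\Lb)$.

\subsection{The Rescaled Equations}\label{SS:rescaled}

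Write $R=re^\phi$ and $b=xzB$. The metric unknown is $m=(\ell,\phi,\Psi,B)$. With $\tilde\gamma=e^{2\phi}\mathring\gamma e^\Psi$ we have
\begin{align*}
\bar g:=\delta^{-1}x\,g&=-4\Omega^2dt\,dv+\big|z^{-1}d\theta-B\,dt\big|^2_{\tilde\gamma},\\
\hat g:=\delta^{-1}x^2g&=-4\Omega^2dx\,dv+\big|\e^{-1}d\theta-x^{-1/2}B\,dx\big|^2_{\tilde\gamma}.
\end{align*}
We take the components of $\bar g$ in the frame $D$, and those of $\hat g$ in the frame $\hat D$, where
\[
D=(\partial_t,\partial_v,z\no),\qquad \hat D=(\partial_x,\partial_v,\e\no)=(x^{-1}D_t,\ D_v,\ x^{-1/2}D_A).
\]
Components are regarded as tensors on $\Sp$. We write $\hat g_0$ for the value of $\hat g$ at $m=0$.

\emph{The Einstein tensor.} The structure functions of the frame $D$ are affine in $z$, and $G$ is unchanged when the metric is multiplied by a constant. Hence the $D$-components of $G(g)=G(e^{-t}\bar g)$ are fixed smooth functions of $(z,m,Dm,D^2m)$. They vanish for $z=0$ and $m=0$. At that point the linearization of $(G_{vv},G_{vA},\hat G_{AB},\tr G_{AB})$ is
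\begin{equation}\label{lin}
\mathcal Lm=\Big(-2\partial_v^2\phi,\ \ \tfrac14\partial_v^2B,\ \ \tfrac12(\partial_t-1)\partial_v\Psi,\ \ -2\partial_t\partial_v\ell-2(\partial_t-1)\partial_v\phi\Big).
\end{equation}
To check this, apply \eqref{S} to $\delta^{-1}g$ in the coordinates $(u,v,y=\theta/\e)$. At $z=0$ the curvature $K$ and all angular derivatives drop out. The background has $\Xb=-rI$, and to first order $X=r^2(\partial_v\phi\,I+\frac12\partial_v\Psi)$ and $\etb=\frac14r^{1/2}\partial_vB$.

\emph{The fluid.} The vector $\hat V=\e rV$ is a unit vector for $\hat g$, with $\hat g(\hat V,\hat D_v)=-q$ and $\hat g(\hat V,\hat D_A)=w_A$. Therefore
\begin{equation}\label{That}
T(\hat D_\alpha,\hat D_\beta)=\e^2x^2\,\hat T_{\alpha\beta}(x,\hat g,U),\qquad \hat T=r^4\big((\rho+p)\hat V^\flat\otimes\hat V^\flat+p\hat g\big).
\end{equation}
In particular the $D$-components of $T$ are $O(\e^2x^2)$. The Euler equations are also invariant under constant rescaling of the metric, so they read
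\begin{equation}\label{calF}
\mathcal F:=x\big(\A^\alpha(x,\hat g,U)\hat D_\alpha U-\mathcal B(x,\hat g,U)\cdot\hat D\hat g-\mathcal C(x,\hat g,U)\big)=0 .
\end{equation}
The coefficients are smooth and independent of $\delta$, and the $\A^\alpha$ are symmetric. By \eqref{symbol}, $\A^x$ and $\A^v$ are positive definite for $\hat g$ near $\hat g_0$. Setting $\hat g=\hat g_0$ and $\e=0$ gives the reduced Euler system.

For the radiation fluid $T$ is trace-free, so $\dv T=0$ is conformally invariant. Thus $(r^4p,s,\hat V)$ satisfies \eqref{Euler} for the metric $\hat g$. In the uniform case we may therefore take $\mathcal C=0$, with $\A^\alpha$, $\mathcal B$ and $\hat T$ independent of $x$. Apart from its scaling symmetry, this is the only property of the radiation fluid that we use.

\section{Initial Data and the Existence Theorem}\label{S:data}

We impose $\Omega=1$ on $\Ho\cup\Hb_0$ and $b=0$ on $\Hb_0$. On the corner sphere $S_{u_\infty,0}$ we impose
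\begin{equation}\label{corner}
R=r,\qquad \tr\chi=-\tr\chib=2/r,\qquad\zeta=0 .
\end{equation}
The free data are $\Psi$ and $U$ on the two hypersurfaces. These hypersurfaces are not characteristic for the fluid. As in \cite{AY}, the data must therefore be \emph{compatible}: their Taylor series at the corner must come from a formal power series solution. This is part of the meaning of ``data'' in Theorem \ref{T1}. Proposition \ref{P:jets} shows that it can be arranged by changing $U$ on $\Hb_0$ within the error allowed in \eqref{follow}.

Our first approximation to the metric is the Minkowski metric with the shear profile added:
\[
m_0=\big(0,\ \log(1+z^2v),\ \e x\psi,\ 0\big).
\]

\begin{theorem}[Existence]\label{T:exist}
Fix a profile, and let $\delta$ be sufficiently small.
\begin{enumerate}
\item[(a)] In the finite case, all data that follow the profile have a smooth development of the form \eqref{metric}. It is defined slightly beyond $u=u_T$ and $v=1$, and
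\begin{equation}\label{est}
m=m_0+O(\e x\mu),\qquad U=U_0+O(\mu).
\end{equation}
\item[(b)] In the uniform case, prescribe $\Psi=\e x\psi$ on $\Ho\cup\Hb_0$ and $U=U_0$ on $\Ho$. There are compatible fluid data on $\Hb_0$ for which the same conclusion holds. The threshold for $\delta$ and the constants in \eqref{est} do not depend on $u_\infty$.
\end{enumerate}
\end{theorem}

\section{The Preliminary Estimates}\label{S:prelim}

\subsection{The Reduced Euler System}

\begin{lemma}[Existence of profiles]\label{L:flow}
Let $\mathcal K$ be a compact set of states, with $P\ge0$ for type (B). There are $\e_*>0$ and a compact set of states $\mathcal K'$ with the following property. Suppose that smooth data on $\{u_\infty\}\times\mathbb R_v\times\Sp$ take values in $\mathcal K$ and satisfy $|\partial_vU|+|\partial_v^2U|\le\e_*$. Then the reduced Euler system has a smooth solution with values in $\mathcal K'$, up to and slightly beyond $u=u_T$.
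\end{lemma}

\begin{proof}
For flows independent of $v$, the system says that
\[
r^3nq,\qquad rHq,\qquad rHw,\qquad s
\]
are independent of $u$. In particular $r^2n/H$ is constant. Since $\partial\log(n/H)/\partial\log n=1-c^2$ is bounded away from zero, this determines $n$ for all $r>0$. On a compact range of $r$, the density stays within a bounded factor of its initial value. For type (B) with $P=0$ initially, the solution has $P=0$ and constant $rq,rw,s$. For the radiation fluid $U$ is constant. So the $v$-independent solutions that start in $\mathcal K$ exist and stay in a compact set.

Now fix $v_0$ and $\theta$. While $U$ stays in a compact set, the characteristic speeds $dv/dx$ are bounded. The solution near $v=v_0$ is then determined by the data on an interval of fixed length. On that interval the data are within $C\e_*$ in $H^2$ of their value at $v_0$. Consider the difference between the solution and the $v$-independent solution with that value. The $H^2$ energy estimate in the domain of determinacy keeps this difference below $C'\e_*$. For small $\e_*$ the solution therefore continues up to the final time. The local solutions agree by uniqueness, and they depend smoothly on $\theta$.
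\end{proof}

\subsection{Estimates on the Incoming Initial Hypersurface}

By \eqref{S}, the equations $(G-\kappa T)(\Lb,\cdot)=0$ on $\Hb_0$ are
\begin{equation}\label{constraints}
\begin{aligned}
\partial_u^2R&=-\tfrac12\big(|\hat\chib|^2+\kappa T_{uu}\big)R,\\
\partial_u(R^2\zeta_A)&=R^2\big(\nabla_A\tr\chib-(\dv\chib)_A+\kappa T_{uA}\big),\\
\partial_u(R^2\tr\chi)&=R^2\big(2\dv\zeta+2|\zeta|^2-2K+\kappa T(L,\Lb)\big).
\end{aligned}
\end{equation}
Together with \eqref{corner}, they determine $(\phi,\partial_v\phi,\partial_vB)$ on $\Hb_0$ from the values of $(\Psi,U)$ there. We denote this triple by $\mathcal I(\Psi,U)$.

\begin{lemma}[Incoming constraints]\label{L:constraints}
On $\Hb_0$ let $U=U_0+O(\mu)$. Let $\Psi=O(\e\mu)$ in the finite case and $\Psi=0$ in the uniform case. Then
\begin{equation}\label{Iest}
\mathcal I(\Psi,U)=(0,z^2,0)+O(\e^2x^3),\qquad R^2\tr\chi=2r+\Lambda_0+O(x\mu).
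\end{equation}
If $U$ changes by $O(\mu^k)$, where $k\ge1$, then $\mathcal I$ changes by $O(\e^2x^3\mu^k)$.
\end{lemma}

\begin{proof}
By \eqref{That},
\[
T_{uu}=O(\e^2x^6),\qquad T_{uA}=O(\e x^4),\qquad T(L,\Lb)=\rho-p+(\rho+p)|w|^2_{\tilde\gamma}=O(x^4).
\]
Suppose first that $\Psi=0$. The first equation becomes $\partial_x^2e^\phi=-\frac12\kappa\e^2x^2\hat T_{xx}e^\phi$, with $\phi=\partial_x\phi=0$ initially. Hence $\phi=O(\e^2x^4)$. The second gives $\partial_t(R^2\zeta)=O(\e x)$, so $\zeta=O(\e x^3)$. Since $R^2K=1-\mathring\Delta\phi$, the third gives
\[
\partial_u(R^2\tr\chi)=-2+\kappa r^2T(L,\Lb)+O(\e x^3).
\]
This proves \eqref{Iest}, because $\partial_v\phi=\frac12\delta\tr\chi$ and $\partial_vB=-4\delta(xz)^{-1}\zeta^\sharp$.

In the finite case, $\Psi$ contributes $O(\e^2)$ to the first equation and $O(\e)$ to the other two, which gives the same bounds. For the last claim, subtract two copies of \eqref{constraints} and integrate in the same order. Each source gains the factor $\mu^k$.
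\end{proof}

\subsection{The Linearized Equations}

Let $\mathcal L_f$ be the linearization of $\mathcal F$ in $U$ at $(\hat g_0,U_0)$, with $\e=0$. It has the form
\[
\mathcal L_f=\A^x\partial_t+x\A^v\partial_v+x\mathcal C',
\]
where the coefficients have bounded derivatives in $(x,v,\theta)$.

\begin{lemma}[Linear estimates]\label{L:linear}
Let $k\ge1$.
\begin{enumerate}
\item[(a)] Let $S=O(\e x\mu^k)$, and prescribe values of the same size for $(\phi',\partial_v\phi',\partial_vB')$ on $\Hb_0$. Then $\mathcal Lm'=S$ has a solution $m'=O(\e x\mu^k)$ with these values, with $\ell'=\Psi'=0$ on $\Ho\cup\Hb_0$, and with $B'=0$ on $\Hb_0$.
\item[(b)] Let $S_f=O(\mu^k)$. Then $\mathcal L_fU'=S_f$ has a solution $U'=O(\mu^k)$ that vanishes on $\Ho$.
\end{enumerate}
If the sources are boundary-flat and the prescribed values are zero, then $m'$ and $U'$ can be taken boundary-flat.
\end{lemma}

\begin{proof}
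(a) Integrate the first two components of \eqref{lin} twice in $v$. Next,
\[
\partial_v\Psi'=2\int_{t_\infty}^te^{t-t'}S_3(t')\,dt',\qquad t_\infty=-\log|u_\infty| .
\]
This is $O(\e x\mu^k)$, since the weight is a multiple of $e^{(1+k/2)t}$. One more integration in $v$ gives $\Psi'$. The last component then gives $\ell'$, by one integration in each of $t$ and $v$. These formulas preserve boundary-flatness.

(b) Extend the coefficients to $v\in\mathbb R$, keeping their bounds and keeping $\A^x,\A^v$ symmetric and positive. Extend $S_f$ with compact support in $v$ and with the same bounds. Solve with zero data at $t_\infty$. Since $\partial_t\A^x=O(x)$, the $H^j(\mathbb R\times\Sp)$ norm defined with the weight $\A^x$ obeys
\[
\tfrac d{dt}\|U'\|_j\le C_j\,x\,\|U'\|_j+C_j\,\mu^k .
\]
As $\int x\,dt$ is bounded, $\|U'\|_j\lesssim\mu^k$. The equation then bounds the $t$-derivatives. If $S_f$ is boundary-flat, extend it by zero to $v<0$. Then $U'=0$ for $v\le0$ because $\A^v>0$, and all derivatives of $U'$ vanish at $t_\infty$.
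\end{proof}

\section{Approximate Solutions}\label{S:approx}

Let $\mathcal E$ denote the $D$-components $vv$, $vA$ and $AB$ of $G-\kappa T$.

\begin{definition}
A pair $(m,U)$ is an \emph{approximate solution of order $k$}, where $1\le k\le\infty$, if it satisfies \eqref{est} and the conditions on $\Omega$ and $b$ of Section \ref{S:data}, and if
\[
\mathcal E=O(\e x\mu^k),\qquad \mathcal F=O(\mu^k),\qquad \mathcal J:=(\phi,\partial_v\phi,\partial_vB)|_{\Hb_0}-\mathcal I(\Psi,U)=O(\e x\mu^k).
\]
It is \emph{initially exact} if $\mathcal E$ and $\mathcal F$ are boundary-flat and $\mathcal J=0$.
\end{definition}

The pair $(m_0,U_0)$ has order $1$. Indeed, for $\psi=0$ the metric is Minkowskian, and $\mathcal L(0,0,\e x\psi,0)=0$. Hence the relevant components of $G$ are $O(\e xz)$. Those of $T$ are $O(\e^2x^2)$, which is also $O(\e x\mu)$. Since $U_0$ solves the reduced system, $\mathcal F=O(\e x)$. Finally $\mathcal J=O(\e^2x^3)$ by Lemma \ref{L:constraints}.

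\subsection{Improving the Order}

\begin{proposition}\label{P:order}
An approximate solution of order $1$ can be changed into one of order $\infty$, without changing $\Psi$ on $\Ho\cup\Hb_0$ or $U$ on $\Ho$. If it is initially exact, the change can be taken boundary-flat.
\end{proposition}

\begin{proof}
Let $(m,U)$ have order $k$. Use Lemma \ref{L:linear} to solve $\mathcal Lm'=-\mathcal E$ with boundary values $-\mathcal J$, and $\mathcal L_fU'=-\mathcal F$. Then $m'=O(\e x\mu^k)$ and $U'=O(\mu^k)$. The components of $\hat g$ change by $O(x^{-1/2}\e x\mu^k)=O(z\mu^k)$. We claim that $(m+m',U+U')$ has order $k+1$.

Since $z$ and $m$ are $O(\mu)$, Taylor's formula shows that the relevant components of $G$ change by $\mathcal Lm'+O(\e x\mu^{k+1})$. By \eqref{That}, those of $T$ change by $O(\e^2x^2\mu^k)$, which is $O(\e x\mu^{k+1})$.

The quantities $\hat g-\hat g_0$ and $U-U_0$ are $O(\mu)$. So is the factor $\e x$ in front of the angular derivatives in \eqref{calF}. Hence $\mathcal F$ changes by $\mathcal L_fU'+O(\mu^{k+1})$. By Lemma \ref{L:constraints}, the new value of $\mathcal J$ is $O(\e^2x^3\mu^k)$. This proves the claim.

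Before passing to the next step, multiply $(m',U')$ by $\varphi(\mu/\mu_k)$. Here $\varphi$ is a compactly supported cutoff equal to $1$ near $0$, and $\mu_k>0$ is a constant. This alters the correction by $O(\mu^\infty)$, so the claim is unaffected. For $k\ge2$ choose $\mu_k$ so small that the derivatives of $(\e x)^{-1}m'$ and $U'$ up to order $k$ are at most $2^{-k}\mu^{k-1}$.

All iterates then stay in one compact set of states, so one threshold for $\delta$ suffices. The series converges with all derivatives. Its tail from the $k$-th term on is $O(\e x\mu^k)$ for $m$ and $O(\mu^k)$ for $U$. Thus the sum has order $\infty$. In the initially exact case, every correction is boundary-flat by Lemma \ref{L:linear}.
\end{proof}

\subsection{Taylor Series on the Initial Hypersurfaces}

\begin{proposition}\label{P:jets}
Let $(m,U)$ have order $k$, where $k=1$ in the finite case and $k=\infty$ in the uniform case. In the finite case let free data satisfying \eqref{follow} be given, with $\Psi$ continuous at the corner. In the uniform case take the free data of $(m,U)$. Then, after $U$ is changed by $O(\mu^k)$ on $\Hb_0$, there is an initially exact approximate solution of order $k$ with these data. No change is needed if the data are compatible.
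\end{proposition}

\begin{proof}
By \eqref{S}, the equations $\mathcal E=0$ can be written as
\begin{equation}\label{normal}
\partial_v^2\phi=N_1,\qquad \partial_v^2B=N_2,\qquad \partial_t\partial_v\Psi=N_3,\qquad \partial_t\partial_v(\ell+\phi)=N_4 .
\end{equation}
The right sides have the following structure.
\begin{itemize}
\item $N_1$ depends only on $U$, on $(\ell,\phi,\Psi)$ and on $\partial_v(\ell,\phi,\Psi)$.
\item $N_2$ contains no $t$-derivative.
\item The only $t$-derivatives in $N_3,N_4$ are $\partial_t\phi$ and $\partial_t\Psi$, and they occur linearly.
\item No $N_i$ contains a second $v$-derivative. In $N_3,N_4$ the terms $\partial_v(\ell,\phi,\Psi)$ occur linearly, and their angular derivatives occur only with a factor $B$.
\item $U$ occurs undifferentiated, with the factor $\e^2x^2$.
\end{itemize}
We first determine the Taylor series that a solution must have on each hypersurface.

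\emph{On $\Ho$.} The first two equations are ordinary differential equations in $v$ for $\phi$ and then $B$. They are solvable for small $\delta$, since \eqref{S1} is linear in $R$ and \eqref{S2} is linear in $\zeta$.

Suppose that the $t$-derivatives of order less than $j$ are known. By \eqref{onlyR}, the fluid equation expresses $\partial_t^jU$ as an affine function of $\partial_t^j\phi$. Apply $\partial_t^j$ to the first equation in \eqref{normal} and $\partial_t^{j-1}$ to the last two. This gives a closed linear system of ordinary differential equations in $v$ for $\partial_t^j(\ell,\phi,\Psi)$. The second equation then gives $\partial_t^jB$. The initial values at $v=0$ come from the data and from \eqref{constraints}, and they involve only the derivatives $\partial_t^iU$ with $i<j$ at the corner.

This determines all derivatives $\partial_t^jU$ at the corner. Compatible data on $\Hb_0$ already have these derivatives. Otherwise we adjust $U$ on $\Hb_0$ by Borel's lemma.

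\emph{On $\Hb_0$.} The values of $(\phi,\partial_v\phi,\partial_vB)$ are $\mathcal I(\Psi,U)$. Suppose that the $v$-derivatives of order less than $j$ are known. For $j\ge2$, the first two equations give $\partial_v^j(\phi,B)$. Because $B=0$ on $\Hb_0$, the last two give linear ordinary differential equations in $t$ for $\partial_v^j(\ell,\Psi)$, with initial values from $\Ho$. Since $\A^v$ is invertible, the fluid equation then gives $\partial_v^jU$. The Taylor series on $\Ho$ satisfies the same recursion at the corner. By uniqueness at each step, the two series agree there.

\emph{Estimates.} The Taylor coefficients of $(m,U)$ satisfy the same recursions up to errors. These errors are $O(\e x\mu^k)$ in the metric equations and their initial values, and $O(\mu^k)$ in the fluid equation. Subtract, and apply Gr\"onwall's inequality at each step. The differences of the coefficients are then $O(\e x\mu^k)$ for $m$ and $O(\mu^k)$ for $U$.

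In the finite case this uses the factor $\e^2$ in front of $U$ in \eqref{normal}. In the uniform case each step may lose a power of $x$, either from inverting $x\A^v$ or from a Gr\"onwall factor $e^{C(t-t')}$. Such losses preserve $O(\mu^\infty)$, because
\begin{equation}\label{absorb}
\int_{t_\infty}^te^{C(t-t')}\mu(t')^M\,dt'\lesssim\mu(t)^M\qquad\text{for }M>2C .
\end{equation}

\emph{Extension.} Extend the differences from $\Ho$ by Borel's lemma in $t$. The remaining differences on $\Hb_0$ vanish to infinite order at the corner. Extending them by Borel's lemma in $v$ therefore does not disturb $\Ho$. The cutoff scales depend only on the constants in the estimates above, so the extensions obey the same bounds. Add them to $(m,U)$.
\end{proof}

\begin{remark}\label{R:vacuum}
For type (B) the first equation in \eqref{Euler} is $V(P)=-N^{-1}P\dv V$. If $P$ vanishes near the corner on $\Ho$, the recursion therefore gives $\partial_t^jP=0$ at the corner for all $j$. In that situation the choice $P=0$ on $\Hb_0$ needs no adjustment.
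\end{remark}

\subsection{The Remaining Einstein Equations}

In the finite case, apply Proposition \ref{P:jets} to $(m_0,U_0)$, and then Proposition \ref{P:order}. In the uniform case, apply them in the opposite order. We obtain an initially exact approximate solution of order $\infty$, with the data required in Theorem \ref{T:exist}. Denote its metric and fluid variables by $(g_a,U_a)$.

\begin{lemma}\label{L:Bianchi}
For $(g_a,U_a)$, all components of $E=G-\kappa T$ are $O(\mu^\infty)$ and boundary-flat.
\end{lemma}

\begin{proof}
Call a quantity negligible if it has these two properties. The pull-back of $E$ to each $\mathcal H_u$ is negligible. So is $\dv E=-\kappa\dv T$, because $\mathcal F$ is. Write
\[
E=du\otimes\xi+\xi\otimes du+E',\qquad E'(\Lb,\cdot)=0 .
\]
Then $E'$ is negligible, and $\xi=0$ on $\Hb_0$ since $\mathcal J=0$. Taking the divergence shows that
\[
\mathbf D_{\mathbf Du}\,\xi+(\Box u)\,\xi+(\dv\xi)\,du+\mathbf D^2u(\xi^\sharp,\cdot)
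\]
is negligible. Here $\mathbf Du=-\frac12\Omega^{-2}L$ and $\mathbf D^2u(L,\cdot)=0$.

The pull-back of this expression to $\mathcal H_u$ is thus a closed linear system of ordinary differential equations along $L$ for the pull-back of $\xi$. Its $\Lb$-component is then a linear equation along $L$ for $\xi(\Lb)$, with leading term $-\Omega^{-2}L(\xi(\Lb))$. In the frame $D$ the coefficients of these equations are $O(1)$. Integration in $v$ shows that $\xi$ is negligible.
\end{proof}

\section{Energy Estimates and the Proof of Theorem \ref{T:exist}}\label{S:energy}

\subsection{The Equations for the Correction}

Let $W^\alpha=g^{\beta\gamma}\big(\Gamma(g)-\Gamma(g_a)\big)^\alpha_{\beta\gamma}$. We solve the Euler equations together with
\begin{equation}\label{reduced}
\Ric_{\alpha\beta}-\mathbf D_{(\alpha}W_{\beta)}=\kappa\big(T_{\alpha\beta}-\tfrac12g_{\alpha\beta}\tr T\big).
\end{equation}
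Let $h$ denote the $D$-components of $\bar g-\bar g_a$, and put
\[
Y=x(U-U_a),\qquad Z=(h,Dh,Y).
\]
Subtract the equations satisfied by $(g_a,U_a)$, and multiply \eqref{calF} by $x$. We obtain
\begin{equation}\label{system}
\begin{aligned}
\bar g^{\alpha\beta}D_\alpha D_\beta h&=Q_1Z+S_1,\\
\A^x\partial_tY+x\A^v\partial_vY+x^{1/2}\A^AD_AY&=Q_2Z+S_2 .
\end{aligned}
\end{equation}
By Lemma \ref{L:Bianchi}, $S_1$ and $S_2$ are $O(\mu^\infty)$ and boundary-flat.

The coefficients $\bar g^{\alpha\beta}$, $\A^\alpha$ and $Q_i$ are smooth functions of $x^{-1}Z$ near zero, and they are $O(1)$ together with their derivatives in that argument. To see this, note that each $\hat D$-component of $\hat g-\hat g_a$ is a component of $h$ times $x^i$ with $i\ge-1$. The change in $\mathcal F$, apart from its principal part, is therefore a bounded multiple of $x^{-1}Z$. The factor $x$ turns it into $Q_2Z$. By \eqref{That}, the change in the right side of \eqref{reduced} is a bounded multiple of $\e^2x^2\cdot x^{-1}Z$. The remaining terms in $Q_1$ are bounded by the first observation on the Einstein tensor in Section \ref{SS:rescaled}, which applies to any metric expressed in the frame $D$.

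Extend $S_1,S_2$ by zero to $\{t<t_\infty\}\cup\{v<0\}$, and cut them off near the future edges of the enlarged rectangle. Extend the coefficients to all $(t,v)$ with the same bounds, so that they are independent of $Z$ away from the rectangle. We do this in such a way that, at $Z=0$, the metric keeps its double null form, the matrix in front of $\partial_tY$ is uniformly positive, and the matrix in front of $\partial_vY$ is nonnegative.

Then $\tau=t+v$ is a time function for \eqref{system}, uniformly in $\delta$ and $u_\infty$. We solve with zero Cauchy data on $\{\tau=t_\infty\}$.

\subsection{The Energy Estimate}

Let $\Gamma$ range over $\partial_t$, $\partial_v$ and the Lie derivatives along the rotations of $\Sp$. Define
\[
\mathbb E_j(\tau)=\sum_{|I|\le j}\int_{\{t+v=\tau\}}|\Gamma^IZ|^2\,dv\,d\mathring\gamma .
\]
Near the rectangle, $x$ and $\mu$ are comparable to their values at $t=\tau$. We make the bootstrap assumption $\mathbb E_8\le\mu^6$. Since $\mu^2\le x$, Sobolev embedding shows that $x^{-1}Z$ is bounded by $C\mu$ together with its derivatives up to order six.

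Commute \eqref{system} with $\Gamma^I$. Multiply the wave equation by $(\partial_t+\partial_v)\Gamma^Ih$ and the fluid equation by $\Gamma^IY$. The commutators $[\Gamma,D]$ are constant multiples of $D$. Since $z$ is bounded, each derivative $D$ is also controlled by the fields $\Gamma$. Hence every commutator term contains at most $j$ derivatives of $Z$, and no inverse power of $z$ appears.

In a nonlinear term the highest derivative may fall on the argument $x^{-1}Z$ of a coefficient. That term then contains a further factor $\Gamma^{I'}Z$ of low order, which is bounded by $Cx$ and cancels $x^{-1}$. We conclude that, for $j=8$ and every $M$,
\begin{equation}\label{energy}
\mathbb E_j(\tau)\le C_j\int_{t_\infty}^\tau\mathbb E_j(\tau')\,d\tau'+C_{j,M}\,\mu(\tau)^M ,
\end{equation}
where $C_j$ does not depend on $M$.

By Gr\"onwall's inequality and \eqref{absorb}, $\mathbb E_8\lesssim\mu^M$ for all $M$. This improves the bootstrap assumption when $\delta$ is small. The solution therefore exists and is smooth on the whole rectangle. By induction the same argument gives \eqref{energy} for every $j$, with no further restriction on $\delta$. Thus $Z=O(\mu^\infty)$.

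\subsection{Recovering the Einstein Equations and the Gauge}

Move the dependence of the principal coefficients on $Z$ to the right side. In each of the sets $\{t<t_\infty\}$ and $\{v<0\}$, the pair $(h,Y)$ then solves a homogeneous linear system whose principal part is that of \eqref{system} at $Z=0$. The energy flux out of either set is nonnegative, so $Z=0$ there. Hence $Z$ is boundary-flat, and the data are attained.

In the part of the rectangle unaffected by the cutoffs, we have $\dv T=0$. The Bianchi identity and \eqref{reduced} give
\[
\Box_gW_\alpha+\Ric_{\alpha\beta}W^\beta=0 ,
\]
and $W$ is boundary-flat. For a small fixed $\alpha>0$, the level sets of $x+\alpha v$ and $v+\alpha x$ are spacelike, because $\hat g=\hat g_0+O(\mu)$. Two such level sets enclose a region that lies in this part of the rectangle and extends beyond $u=u_T$ and $v=1$. In that region $W=0$, so \eqref{EE} holds. For type (B), $P\ge0$ is preserved along the flow by the equation in Remark \ref{R:vacuum}.

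It remains to restore the form \eqref{metric}. Let $t+t_1$ and $v+v_1$ be optical functions for $g$, with $t_1=0$ on $\Hb_0$ and $v_1=0$ on $\Ho$. The eikonal equations read
\[
\partial_vt_1=S_3+Q_3(Dt_1),\qquad (\partial_t+zB\cdot\no)v_1=S_4+Q_4(Dv_1).
\]
Here $S_3,S_4$ are $O(\mu^\infty)$ and boundary-flat. Each $Q_i$ is a quadratic form with $O(1)$ coefficients plus a linear form with $O(\mu^\infty)$ coefficients.

Integrate these equations and their derivatives along characteristics, using \eqref{absorb}. This shows that $t_1$ and $v_1$ exist, are $O(\mu^\infty)$, and are boundary-flat. The same holds for the change in $\theta$ obtained by transport from $\Hb_0$ along the new outgoing generators. In the new coordinates $g$ has the form \eqref{metric}, the data are unchanged, and $(m,U)$ differs from the approximate solution by $O(\mu^\infty)$. This proves Theorem \ref{T:exist}. \qed

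\begin{remark}[Cold fluids]\label{R:cold}
Let $n+e(n,s)$ be an equation of state of type (A), with $e\ge0$ and pressure $P$. Consider $\rho=n+\alpha^2e$ and $p=\alpha^2P$, where $\delta\le\alpha\le1$. The sound speed is comparable to $\alpha$. For profiles with uniform bounds, Theorem \ref{T:exist}(a) holds uniformly in $\alpha$.

Indeed, put $f=1/(\rho+p)$ and $a=f/(n\partial_nP)$. The Euler equations are \eqref{Euler} with an extra factor $\alpha^2$ in front of $f\,\Pi\,\mathbf DP$. The coefficients are smooth for $\alpha\in[0,1]$, and the matrices in front of $\partial_xU$ and $\partial_vU$ stay invertible. We used their symmetry only in Lemma \ref{L:linear}(b) and in this section. In both places, replace the unknown perturbation $P'$ of $P$ by $\alpha P'$. The system becomes symmetric, and its coefficients stay bounded because $P'$ enters the second equation only with the factor $\alpha^2$.

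In Lemma \ref{L:linear}(b) we then recover $P'=O(\mu^k)$ from the first equation, which is a transport equation. In \eqref{system}, $P'$ enters the wave equation with the factor $\e^2=\delta\le\alpha$, so $Q_1$ stays bounded. A higher power of $\mu$ in the bootstrap assumption keeps $\alpha^{-1}x^{-1}Z$ small.
\end{remark}

\section{The Formation of Trapped Surfaces}\label{S:trapped}

\subsection{The Null Expansions}

\begin{lemma}[Expansions of the spheres]\label{L:expansion}
The solution of Theorem \ref{T:exist} satisfies $r\tr\chib=-2+O(\e x)$ and
\begin{equation}\label{trchi}
r^2\tr\chi=2r-F_v(\theta)+\Lambda_v(u,\theta)+O(\delta^\nu).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{est}. By \eqref{est} and \eqref{qw},
\[
\delta r^2\big(|\hat X|^2+\kappa T(L,L)\big)=\tfrac14|\partial_v\psi|^2+\kappa r^4(\rho+p)q^2+O(\mu),
\]
where the right side is evaluated on the profile. By \eqref{cons}, its integral over $[0,v]$ at fixed $u$ is $F_v+\Lambda_0-\Lambda_v+O(\mu)$. Integrating \eqref{S1} gives
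\[
2r\,\Omega^{-2}LR=2r\,LR\big|_{v=0}-F_v-\Lambda_0+\Lambda_v+O(\mu).
\]
By Lemma \ref{L:constraints}, the first term on the right is $2r+\Lambda_0+O(\mu)$. Finally, $\tr\chi=2\Omega^{-1}LR/R$, and $r\ell$ and $r\phi$ are $O(\delta^\nu)$.
\end{proof}

For a positive function $\sigma$ on $\Sp$, put
\[
\mathcal N(\sigma)=1-\mathring\Delta\log\sigma-\frac F{2\sigma}.
\]

\begin{lemma}[Expansions of graphs]\label{L:graph}
Let $\sigma$ be smooth, with values in the range of $r$. The section $\{r=\sigma(\theta)\}$ of $\Hb_\delta$ has negative expansion along $e_3$. Along the conjugate null normal its expansion $\tr\chi'$ satisfies
\begin{equation}\label{graph}
\sigma^2\tr\chi'=2\sigma\,\mathcal N(\sigma)+\Lambda(-\sigma,\theta)+O(\delta^\nu).
\end{equation}
The formula is local, and it is uniform when $\log\sigma$ ranges over a bounded set of smooth functions.
\end{lemma}

\begin{proof}
The expansion along $e_3$ is $\tr\chib$ for every section of $\Hb_\delta$. The graph has a tangent frame $e_A'=e_A+k_Ae_3$ and the null normal $e_4'=e_4+2k^Ae_A+|k|^2e_3$, where $k$ is determined by $d\sigma$, $\Omega$ and $b$.

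Expand $\chi'_{AB}=-g(e_4',\mathbf D_{e_A'}e_B')$. The tensor $\chi$ enters only through $\mathbf D_{e_A}e_B$, with coefficient one. Hence $\tr\chi'-\tr\chi$ is a smooth expression in $\sigma$, in $(\gamma,\Omega,b,\zeta)$, and in their derivatives along $\Hb_\delta$. By \eqref{est}, on a bounded range of $r$ these four quantities are within $O(\delta^\nu)$ of their values on a Minkowski cone.

On that cone $\tr\chi=2/\sigma$ and $\tr\chib=-2/\sigma$ along the graph. The graph has metric $\sigma^2\mathring\gamma$, so the Gauss equation gives
\[
-\tfrac14\tr\chi'\tr\chib=\sigma^{-2}(1-\mathring\Delta\log\sigma).
\]
For our solution we therefore have $\tr\chi'-\tr\chi=-2\sigma^{-1}\mathring\Delta\log\sigma+O(\delta^\nu)$. Now use \eqref{trchi}.
\end{proof}

\subsection{The Limiting Horizon}

\begin{lemma}\label{L:horizon}
Let $F\ge0$ be smooth and not identically zero. Then \eqref{horizon} has a unique smooth positive solution, and it satisfies \eqref{rFbounds}. There are smooth functions $\sigma_\pm$, arbitrarily close to $r_F$, with $\mathcal N(\sigma_-)<0<\mathcal N(\sigma_+)$ and $\sigma_-<r_F<\sigma_+$.
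\end{lemma}

\begin{proof}
Put $k(\theta,\theta')=-\log\frac{1-\theta\cdot\theta'}2\ge0$, and define
\[
\log\sigma_1(\theta)=\frac1{4\pi\bar F}\int_{\Sp}k(\theta,\theta')F(\theta')\,d\theta'+C,
\]
where $C$ is chosen so that $\max\sigma_1=\bar F/2$. Then $\mathring\Delta\log\sigma_1=1-F/\bar F$, and so $\mathcal N(\sigma_1)\le0$. The constant $\sigma_2=\frac12\max F$ satisfies $\sigma_2\ge\sigma_1$ and $\mathcal N(\sigma_2)\ge0$. The method of sub- and supersolutions gives a smooth solution of $\mathcal N(r_F)=0$ with $\sigma_1\le r_F\le\sigma_2$.

Let $A=\max F/\bar F$. Under the normalized area measure, $(1-\theta\cdot\theta')/2$ is uniformly distributed on $[0,1]$. The integral term in $\log\sigma_1$ therefore lies between $0$ and
\[
A\int_0^{1/A}(-\log y)\,dy=1+\log A .
\]
Thus $\sigma_1\ge\bar F/(2eA)$, which proves \eqref{rFbounds}.

If $e^{\xi_1}$ and $e^{\xi_2}$ are two solutions, then
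\[
\int_{\Sp}|\no(\xi_1-\xi_2)|^2+\tfrac12F\,(e^{-\xi_2}-e^{-\xi_1})(\xi_1-\xi_2)=0 ,
\]
which forces $\xi_1=\xi_2$. Finally, the operator $-\mathring\Delta+F/(2r_F)$ is positive. Let $\xi>0$ solve $\big(-\mathring\Delta+F/(2r_F)\big)\xi=1$. Then $\sigma_\pm=r_Fe^{\pm\alpha\xi}$ satisfies $\mathcal N(\sigma_\pm)=\pm\alpha+O(\alpha^2)$, and we take $\alpha>0$ small.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Existence is Theorem \ref{T:exist}(a), and (i) follows from Lemma \ref{L:expansion}.

For (iii), choose $\sigma_->\max\big(|u_T|,(1-\beta)r_F\big)$ and put $\Lambda_*=\min\big(\sigma_-|\mathcal N(\sigma_-)|\big)$. By \eqref{rFbounds}, $\sigma_-<|u_\infty|$. By Lemma \ref{L:graph}, the graph of $\sigma_-$ is trapped for small $\delta$.

For (ii) we use the following comparison principle. Let $\tilde u$ be an optical function with $-\mathbf D\tilde u$ future-directed, and let $\Sigma$ be a closed spacelike surface. At a minimum point of $\tilde u|_\Sigma$, the vector $-\mathbf D\tilde u$ is a null normal of $\Sigma$, and
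\[
0\le\Delta_\Sigma\tilde u=\Theta_\Sigma-\Theta_{\tilde u} .
\]
Here $\Theta_\Sigma$ and $\Theta_{\tilde u}$ are the expansions of $\Sigma$ and of the level set of $\tilde u$ along $-\mathbf D\tilde u$. So if $\Sigma$ is trapped, then $\Theta_{\tilde u}<0$ at that point.

Let $\Sigma\subset\mathcal D$ be trapped, and first take $\tilde u=u$. Then $\tr\chi<0$ at a point where $r|_\Sigma$ is largest. Since $F_v\le F$ and $\Lambda_v\ge0$, formula \eqref{trchi} gives
\begin{equation}\label{outer}
\max_\Sigma r\le\tfrac12\max F+C\delta^\nu<|u_\infty| .
\end{equation}
Thus $\Sigma$ does not meet $\Ho$. It does not lie in $\Hb_0$, where $\tr\chi>0$.

Next choose $\sigma_+<(1+\beta)r_F$. Let $\tilde u$ be the outgoing optical function that equals $u/\sigma_+(\theta)$ on $\Hb_\delta$. It solves
\[
\partial_v\tilde u=z^2\,\frac{\Omega^2\,|\no\tilde u|^2_{\tilde\gamma}}{(\partial_t+zB\cdot\no)\tilde u}.
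\]
The Hamiltonian of this equation is $O(\delta)$. By the method of characteristics, $\tilde u$ is smooth on the part of $\mathcal D$ allowed by \eqref{outer}, and $\tilde u=u/\sigma_++O(\delta)$ there.

For $k\ge1$, the level set $\{\tilde u=-k\}$ meets $\Hb_\delta$ in the graph of $k\sigma_+$. Since $\mathcal N(k\sigma_+)\ge\mathcal N(\sigma_+)>0$ and $\Lambda\ge0$, its expansion on $\Hb_\delta$ is positive by \eqref{graph}. By the Raychaudhuri equation and $\rho+p\ge0$, the expansion is then positive to the past of $\Hb_\delta$ as well. The comparison principle gives $\min_\Sigma\tilde u>-1$. Hence $r<(1+\beta)r_F$ on $\Sigma$ for small $\delta$. \qed

\subsection{Proof of Theorem \ref{T2}}

Let $U_{\rm in}=(P,s,q,w)$ be the given fluid pulse. For large $\lambda$, the data $U_{\rm in}(\lambda^{-2}v,\theta)$ satisfy the hypothesis of Lemma \ref{L:flow}. Let $(\tilde P,\tilde s,\tilde q,\tilde w)$ be the resulting solution. It takes values in a compact set that is independent of $\lambda$.

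The map $(v,y)\mapsto(\lambda^2v,\lambda y)$ is a homothety of $-4\,du\,dv+r^2|dy|^2$. Therefore
\[
U_0(u,v,\theta)=(\tilde P,\tilde s,\lambda\tilde q,\tilde w)(u,\lambda^2v,\theta)
\]
solves the reduced Euler system with the prescribed data on $\Ho$. The profile $(\psi,U_0)$ has flux $F$. By \eqref{Lambda},
\[
\Lambda\le C\kappa=C\lambda^{-2}.
\]
Choose $\lambda_0$ so that this is at most $\Lambda_*$, and also less than $\min F-2|u_T|$ if that number is positive. On $\Hb_0$ take $\Psi=0$ and the fluid data given by Proposition \ref{P:jets}. The conclusions now follow from Theorem \ref{T1}.

For type (B), the flow lines of \eqref{V0} satisfy $dv/du=O(\lambda^{-2})$. Hence $P=0$ near $v=0$ and $v=1$ for all $u$, once $\lambda$ is large. By Remark \ref{R:vacuum} we may take $P=0$ on $\Hb_0$. Then \eqref{constraints} gives $R=r$, $\zeta=0$ and $\tr\chi=2/r$, which are the data of a Minkowski cone. \qed

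\subsection{Proof of Theorem \ref{T3}}

For the radiation fluid the reduced Euler system is autonomous in $x$. Solve it as in the previous proof, with the data placed at $x=0$, and call the solution $U_*$. The profile for the initial cone $\Ho$ is then
\[
U_0(x,v,\theta)=U_*\big(x-|u_\infty|^{-1},v,\theta\big).
\]
Its bounds do not depend on $u_\infty$. Neither does $F$, since $r^4(\rho+p)=4P$. Also $\Lambda\le C\lambda^{-2}\int r^{-2}\,du\le C'\lambda^{-2}$, uniformly in $u_\infty$.

Theorem \ref{T:exist}(b) and Lemma \ref{L:expansion} give the solution and \eqref{trchi} with uniform constants. After \eqref{outer}, the proof of Theorem \ref{T1} takes place in a fixed bounded range of $r$, and so does the proof of (iii). Hence $\lambda_0$ and $\delta_0(\lambda)$ do not depend on $u_\infty$.

Finally, fix $\lambda$ and $\delta$, and let $u_\infty\to-\infty$. By \eqref{est} and the Arzel\`a--Ascoli theorem, a subsequence of the solutions converges smoothly on compact sets. The limit solves \eqref{EE} for $-\infty<u\le u_T$. It satisfies \eqref{est} and \eqref{trchi} with the profile $(\psi,U_*)$. Since $\mu\to0$ as $u\to-\infty$, it attains the stated data at past null infinity. The proof of Theorem \ref{T1} applies to it without change. \qed

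\end{document}
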